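\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}[1]{\mathbb{F}_{#1}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\np}{\ensuremath{\mathsf{NP}}}
\newcommand{\VS}{\textnormal{\textsc{Vector-Sum}}}
\DeclareMathOperator{\RM}{RM}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pole}{pole}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{$N^{1/8-\varepsilon}$ Hardness for Reed--Muller Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

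\begin{abstract}
  We prove that the distance from a given word to a bivariate Reed--Muller code
  of length $N$ is \np-hard to approximate within a factor $N^{1/8-\varepsilon}$.
  The codes are unpunctured, the field has size $\sqrt N$, and the characteristic
  can be any fixed prime. Earlier \np-hardness results for polynomial codes,
  such as those of Guruswami and Vardy and of Gopalan, Khot and Saket, encode the
  instance in the choice of evaluation points. For codes of full length we know of
  no earlier hardness of approximation. Two variables are necessary,
  since in one variable a factor of $2$ is achievable in polynomial time.
  The same reduction shows that the symmetric rank of a tensor over a finite field
  is \np-hard to approximate within a polynomial factor.

  The proof has a parallel in the idea, used by Huang for hypergraph coloring, of reading
  a \emph{superposition} of assignments as a \emph{covering}.
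  We show that a light error pattern with a suitable syndrome amounts to a covering
  of a prescribed point set by few plane curves. The Weil bound limits the degrees
  of these curves, and one of them then yields a satisfying assignment.
  The reduction is deterministic and does not use the PCP theorem.
\end{abstract}

\section{Introduction}
For a prime power $q$ and integers $m \ge 1$ and $0 \le r \le m(q-1)$, the
\emph{Reed--Muller code} $\RM_q(r,m)$ is the space of functions
$\F{q}^m \to \F{q}$ given by polynomials of total degree at most $r$.
Its length is $N=q^m$. In the \emph{decoding problem} we are given $q$, $r$ and the table
of a function $\beta:\F{q}^m \to \F{q}$, and we want the Hamming distance
$\dist(\beta,\RM_q(r,m))$. An algorithm approximates this distance within a factor
$g$ if its output lies between the distance and $g$ times the distance.

When the code is an arbitrary linear code supplied with the input, decoding is
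\np-hard \cite{bmt}. It remains so for every constant approximation factor
\cite{abss} and for the factor $N^{c/\log\log N}$ \cite{dkrs}. Polynomial factors
were reached in 2026 by reductions based on moments \cite{openai}; see also
\cite{gao}. These reductions design the code along with the word.

Bruck and Naor \cite{bn} introduced decoding \emph{with preprocessing}, in which
the code is fixed in advance and only the word varies. Constant-factor hardness
in this model was proved in \cite{fm,akkv}. The strongest bound that we know of is
due to Khot, Popat and Vishnoi \cite{kpv}, who rule out the factor
$2^{(\log N)^{1-\varepsilon}}$ by a quasi-polynomial reduction. Here too the codes
are made for the purpose of the proof.

Much less is known about the classical algebraic codes. Guruswami and Vardy
\cite{gv} proved that decoding Reed--Solomon codes is \np-hard, and Gandikota,
Ghazi and Grigorescu \cite{ggg} extended this to a smaller decoding radius.
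Both works use an exponentially large field and a set of evaluation points that
depends on the instance. Gopalan, Khot and Saket \cite{gks} proved strong hardness
for fitting multivariate polynomials, again on a set of points chosen by the
reduction. For Reed--Solomon codes of full length, Cheng and Wan \cite{cw} gave
reductions from the discrete logarithm problem.

For $m=1$ the approximation problem is easy. Every word is within distance $q-r-1$
of the code, and unique decoding finds the distance whenever it is at most half
of that. This gives a factor of $2$. For $m \ge 2$ there are efficient algorithms for
list decoding \cite{pw} and, over small fields, for random errors well beyond the
minimum distance \cite{ssv,kp}. To our knowledge, however, a constant-factor
approximation for arbitrary words had not been ruled out.

The question has a counterpart for tensors. The \emph{symmetric rank} over $\F{q}$
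of a symmetric tensor $T$ of order $D$ is the least number of terms in an
expression $T=\sum_l c_l\, a_l^{\otimes D}$, with scalars $c_l$ and vectors $a_l$
over $\F{q}$. Its connection with Reed--Muller syndromes is used, for example, by
Kopparty and Potukuchi \cite{kp}. Tensor rank is \np-hard \cite{hastad}, and so is
symmetric rank in characteristic zero \cite{shitov}. The published
inapproximability factors for tensor rank are constants slightly above $1$
\cite{bijl,swernofsky}.

We prove that the decoding problem is hard to approximate within a polynomial
factor as soon as there are two variables.

\begin{theorem}\label{thm:rm}
  Fix a prime $p$, an integer $m \ge 2$ and $\varepsilon>0$. Given a power $q$ of $p$,
  a degree $r$ and a word $\beta$, it is \np-hard to approximate
  $\dist(\beta,\RM_q(r,m))$ within a factor $q^{1/4-\varepsilon}$.
  In particular, for $m=2$ it is \np-hard to achieve the factor $N^{1/8-\varepsilon}$.
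\end{theorem}

\begin{theorem}\label{thm:sym}
  Fix a prime $p$ and $\varepsilon>0$. Given a power $q$ of $p$ and a symmetric tensor
  $T \in (\F{q}^3)^{\otimes D}$ with $D<q$, listed by its $\binom{D+2}{2}$ entries
  up to symmetry, it is \np-hard to approximate the symmetric rank of $T$ over
  $\F{q}$ within a factor $D^{1/4-\varepsilon}$.
\end{theorem}

\begin{corollary}\label{cor:pre}
  For every $\varepsilon>0$ there is an explicit sequence of binary linear codes for
  which decoding with preprocessing cannot be approximated in polynomial time within
  $N^{1/16-\varepsilon}$, where $N$ is the length, unless
  $\np \subseteq \mathsf{P}/\mathrm{poly}$.
\end{corollary}

The Reed--Muller codes in our reduction have rate close to $1$, and the field grows
with the instance. The proof does not apply to binary Reed--Muller codes, to tensors
of fixed order, or to rank over $\mathbb{C}$.

\subsection{Proof Overview}
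Khot and Saket \cite{ks} say that several assignments satisfy an equation
\emph{in superposition} if the equation holds once each monomial is replaced by its
sum over the assignments. The syndrome of an error pattern for a Reed--Muller code
is just such a list of sums, one for each monomial of degree at most $D$.
Decoding therefore asks for the smallest superposition of points with a given
syndrome. Superposition has recently been used to prove hardness of rank minimization
\cite{grt}, where the reduction is free to choose its linear constraints.
We have no such freedom. The constraints are fixed, and we must write down the value
of \emph{every} monomial without knowing a satisfying assignment.

Huang \cite{huang} observed that, for an odd number of assignments over $\F{2}$,
superposition is a covering condition: each equation has to be satisfied by an odd
number of them. We also work with a covering, because a covering problem can be written
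down without knowing who covers what. Our assignments are plane curves, and the
objects to be covered are the points of a set $\cP$. The syndrome is the sum of the
evaluations at these points. We place $\cP$ in an extension field, so that an error
pattern cannot use its points directly. Words defined by points of an extension field
also appear in \cite{cw}.

In Section \ref{sec:prelim} we prove the correspondence between superposition and covering that we need.
In one direction, suppose that a curve $y=U(z)$ has degree $\Delta<q/D$. By
interpolation, its $q$ points over $\F{q}$ can stand in for all the points of $\cP$ that
lie on it, however many there are. In the other direction, a small superposition,
together with $\cP$, lies on a curve of low degree. We isolate each component of that
curve by multiplying with a low-degree polynomial, much as single assignments are
isolated in \cite{dg,ks}. A component of degree $\gamma$ then has to carry nearly
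$\gamma D$ points over $\F{q}$. Structure theorems of this kind are classical in the study
of the Cayley--Bacharach property \cite{ep,couvreur}. What matters for us is their
combination with the Weil bound. An irreducible curve of moderate degree has at most
about $q$ points over $\F{q}$, so $\gamma$ is at most about $q/D$. The ratio of $q$ to $D$
thus fixes the degree of the curves that may be used.

It remains to make covering by such curves hard. In Section \ref{sec:cong} we encode a
witness as a single polynomial of bounded degree that satisfies a congruence. This is a
polynomial version of a construction of Manders and Adleman \cite{ma}. We randomize the
witness so that its values are uniformly distributed, following the use of randomized
proofs for covering by Feige and Kilian \cite{fk}. In Section \ref{sec:points} we turn the
congruence into a set $\cP$ of about $Q^2$ points, where $Q$ is slightly below $q^{1/4}$.
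If there is a witness, then about $Q$ curves cover $\cP$. Otherwise each usable curve
contains very few points of $\cP$, and nearly $Q^2$ curves are needed.
Section \ref{sec:main} combines these steps.

\section{Preliminaries}\label{sec:prelim}
We fix the prime $p$ throughout. All finite fields are subfields of an algebraic closure
$\Fb$ of $\F{p}$. A \emph{form} is a homogeneous polynomial in three variables over $\Fb$.
Curves lie in the projective plane over $\Fb$, and irreducibility of curves is meant over
$\Fb$. We identify a point $(z,y) \in \Fb^2$ with the vector $(1,z,y)$. A projective point is
\emph{rational} if it has a coordinate vector in $\F{q}^3$.

\subsection{Syndromes and Superposition}
\begin{definition}[Superposition]
  A \emph{target set} is a finite nonempty set $\cP \subseteq \Fb^2$ that is closed under
  $(z,y) \mapsto (z^q,y^q)$ and contains no rational point.
  Nonzero vectors $a_1,\ldots,a_w \in \F{q}^3$ \emph{match $\cP$ in superposition},
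  in degree $D$, if there are $c_1,\ldots,c_w \in \F{q}$ such that
  \[
  \sum_{l=1}^{w} c_l f(a_l) = \sum_{P \in \cP} f(P)
  \qquad \text{for every form $f$ of degree $D$.}
  \]
  Let $\rk_D(\cP)$ be the least such $w$. Let $\wt_D(\cP)$ be the least such $w$ when
  every $a_l$ is required to have first coordinate $1$.
\end{definition}
Clearly $\rk_D(\cP) \le \wt_D(\cP)$. These are the two quantities in our theorems.

\begin{lemma}\label{lem:syndrome}
  Fix $m \ge 2$. From a target set $\cP$ and $D<q$ one can compute, in time polynomial in
  $q$ and the description of $\cP$,
  \begin{itemize}
    \item a word at distance exactly $\wt_D(\cP)$ from $\RM_q(m(q-1)-D-1,m)$, and
    \item a symmetric tensor in $(\F{q}^3)^{\otimes D}$ of symmetric rank exactly $\rk_D(\cP)$.
  \end{itemize}
\end{lemma}
\begin{proof}
  For $f \in \F{q}[x_1,\ldots,x_m]$ of degree at most $D$, put
  $\sigma(f)=\sum_{(z,y) \in \cP} f(z,y,0,\ldots,0)$. This value is fixed by the $q$-th
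  power map, so it lies in $\F{q}$. Since $D<q$, the monomials of degree at most $D$ are
  linearly independent as functions on $\F{q}^m$. Hence we can solve a linear system to find
  $\beta$ with $\sum_{a} \beta(a) f(a)=\sigma(f)$ for all such $f$.

  The dual of $\RM_q(D,m)$ is $\RM_q(m(q-1)-D-1,m)$ \cite{dgm}. So the distance from
  $\beta$ to the latter code is the least weight of a word $\eta$ with
  $\sum_a \eta(a)f(a)=\sigma(f)$ for all such $f$. A superposition counted by $\wt_D(\cP)$
  gives such a word, supported on $\F{q}^2 \times \{0\}$. Conversely, projecting the support
  of $\eta$ to the first two coordinates gives a superposition that is no larger.

  For the second item take $\sum_{P \in \cP} P^{\otimes D}$, whose entries are the values of
  $\sigma$ on the monomials in $x_1,x_2$. Comparing entries shows that its symmetric
  decompositions are exactly the superpositions that match $\cP$.
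\end{proof}

\subsection{Plane Curves}
We use three standard facts. The first is B\'ezout's theorem, along with a statement
contained in its proof in \cite[Section 5.3]{fulton}. That proof shows that the forms of
degree $a+b$ map onto the coordinate ring of the intersection.

\begin{fact}\label{fact:bezout}
  Two coprime forms of degrees $a$ and $b$ have at most $ab$ common zeros in the projective
  plane. For each common zero there is a form of degree $a+b$ that is nonzero there and
  vanishes at all the others.
\end{fact}

\begin{fact}\label{fact:weil}
  An irreducible curve of degree $\gamma$ has at most $q+1+\gamma^2\sqrt q$ rational points.
\end{fact}
For a curve defined over $\F{q}$, possibly singular, the Weil bound in the form of Aubry and
Perret \cite{ap} gives $q+1+(\gamma-1)(\gamma-2)\sqrt q$. The rational points of any other
irreducible curve also lie on its distinct Frobenius conjugate, so there are at most
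$\gamma^2$ of them.

Let $E$ be a function field in one variable over $\Fb$. For a place of $E$ with normalized
valuation $v$, write $\pole_v(\varphi)=-v(\varphi)$. The \emph{number of poles} of
$\varphi \in E$ is $\sum_v \max\{0,\pole_v(\varphi)\}$.

\begin{fact}[{\cite[Theorem 1.4.11]{stichtenoth}}]\label{fact:poles}
  The number of poles of a nonconstant $\varphi \in E$ is $[E:\Fb(\varphi)]$.
\end{fact}

\subsection{Superposition and Covering}
A covering of a target set by graphs of polynomials gives a superposition.

\begin{lemma}\label{lem:covtosup}
  Let $\Delta \ge 1$ and $D\Delta<q$. If a target set $\cP$ is covered by $K$ graphs $y=U(z)$,
  with $U \in \F{q}[z]$ of degree at most $\Delta$, then $\wt_D(\cP) \le Kq$.
\end{lemma}
\begin{proof}
  Assign each point of $\cP$ to the first graph that contains it. Fix one graph $y=U(z)$, and
  let $S$ be the set of first coordinates of the points assigned to it. All the graphs are
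  defined over $\F{q}$, so $S$ is closed under the $q$-th power map.

  Let $\Lambda_a \in \F{q}[z]$, for $a \in \F{q}$, be the Lagrange basis for the nodes $\F{q}$.
  Then $c_a=\sum_{\alpha \in S}\Lambda_a(\alpha)$ lies in $\F{q}$. For a form $f$ of degree $D$,
  the polynomial $f(1,z,U(z))$ has degree less than $q$, and therefore
  \[
  \sum_{\alpha \in S} f(1,\alpha,U(\alpha)) = \sum_{a \in \F{q}} c_a f(1,a,U(a))\,.
  \]
  Summing over the $K$ graphs proves the lemma.
\end{proof}

For the converse, call a finite set $Z$ of projective points, with chosen coordinate vectors,
\emph{$D$-balanced} if there are \emph{nonzero} weights $c_P \in \Fb$ such that
$\sum_{P \in Z} c_P f(P)=0$ for every form $f$ of degree $D$.

\begin{lemma}\label{lem:onecurve}
  Let $Z$ be a nonempty $D$-balanced subset of an irreducible curve of degree
  $\gamma \le D/2$. Then $|Z| \ge \gamma(D-2\gamma)$.
\end{lemma}
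\begin{proof}
  Let $C$ be the form that defines the curve, and let $b=D-\gamma$. The space of forms of
  degree $b$ modulo multiples of $C$ has dimension
  \[
  \binom{b+2}{2}-\binom{b-\gamma+2}{2}=\sum_{i=0}^{\gamma-1}(b+1-i) > \gamma(D-2\gamma)\,.
  \]
  If $|Z|<\gamma(D-2\gamma)$, then some form of degree $b$ vanishes on $Z$ and is coprime
  to $C$. By Fact \ref{fact:bezout}, there is then a form of degree $\gamma+b=D$ that is
  nonzero at exactly one point of $Z$. This is impossible for a $D$-balanced set.
\end{proof}

The next theorem recovers a covering from any small superposition.

\begin{theorem}\label{thm:suptocov}
  Let $\cP$ be a target set with $\rk_D(\cP) \le w$, and suppose that
  $e:=\lceil \sqrt{2(w+|\cP|)}\, \rceil$ is at most $D/6$. Then $\cP$ is covered by a family of
  irreducible curves such that
  \begin{itemize}
    \item the sum of their degrees is at most $2(w+|\cP|)/D$, and
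    \item each curve of degree $\gamma$ in the family has at least $\gamma(D-3e)-|\cP|$
      rational points.
  \end{itemize}
\end{theorem}
\begin{proof}
  Take a smallest superposition that matches $\cP$. Its weights are nonzero and its vectors
  represent distinct rational points. Let $Z$ consist of these points and the points of $\cP$,
  the latter with weight $-1$. No point of $\cP$ is rational, so nothing cancels and $Z$ is
  $D$-balanced. Denote its weights by $c_P$.

  Since $\binom{e+2}{2}>w+|\cP| \ge |Z|$, some nonzero form of degree $e$ vanishes on $Z$.
  Among its irreducible factors choose a minimal family $C_1,\ldots,C_k$ whose curves cover $Z$,
  and let $\gamma_i=\deg C_i$. Let $Z_i$ be the set of points of $Z$ that lie on the $i$-th curve
  and on no other. These sets are disjoint, and they are nonempty by minimality.

  We isolate $Z_i$ with the form $g_i=\prod_{j \ne i} C_j$, of degree $e_i \le e$. On $Z$ it is
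  nonzero exactly at the points of $Z_i$. For every form $f$ of degree $D-e_i$,
  \[
  \sum_{P \in Z_i} \bigl(c_P\, g_i(P)\bigr) f(P) = \sum_{P \in Z} c_P\, (g_i f)(P) = 0\,.
  \]
  So $Z_i$ is $(D-e_i)$-balanced, and Lemma \ref{lem:onecurve} gives
  \[
  |Z_i| \ge \gamma_i(D-e_i-2\gamma_i) \ge \gamma_i(D-3e) \ge \gamma_i D/2\,.
  \]
  Summing over $i$ gives the first item. The second holds because every point of
  $Z_i \setminus \cP$ is rational.
\end{proof}

\section{Hardness for Polynomial Congruences}\label{sec:cong}
An instance of \VS{} of size $n$ consists of nonempty sets $V_1,\ldots,V_n \subseteq \F{p}^n$,
each with at most three elements. It is \emph{satisfiable} if there are $v_i \in V_i$ with
$\sum_i v_i=0$.

This problem is \np-hard, by reduction from \textsc{1-in-3-Sat} without negations
\cite{schaefer}. Use one coordinate for each occurrence of a variable in a clause. The set for a
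variable consists of $0$ and the indicator vector of its occurrences. The set for a clause
consists of the negatives of the unit vectors of its three occurrences. A choice sums to zero
exactly when, in each clause, the selected occurrence is true and the other two are false.
Padding with zero coordinates and with sets $\{0\}$ makes the two size parameters equal, and lets
us assume that $n$ is sufficiently large.

Put $\ell=\max\{p,3\}$. For $Q=p^s$, let $\cA$ be the set of $\alpha \in \F{Q}$ with
$\F{p}(\alpha)=\F{Q}$. Given $F \in \F{p}[z]$, $G \in \F{p}[z,x]$ and an integer $\delta$, call a
polynomial $X(z)$ a \emph{solution} if
\[
\deg X \le \delta \qquad \text{and} \qquad G(z,X(z)) \equiv 0 \pmod{F(z)}\,.
\]

\begin{theorem}\label{thm:cong}
  From a \VS{} instance of size $n$ and an integer $s \ge 2$ one can compute $F$, $G$ and $\delta$,
  deterministically and in time polynomial in $n$ and $Q=p^s$, so that the following hold.
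  \begin{itemize}
    \item $F$ has no root in $\F{Q}$, and $1 \le \delta<\deg F=O(s(n+s)^2)$. Both $\delta$ and
      $\deg F$ depend only on $n$ and $s$. As a polynomial in $x$, $G$ is monic of degree $\ell$,
      and its coefficients have degree less than $\deg F$ in $z$.
    \item For a satisfiable instance, there is a distribution on solutions $X \in \F{p}[z]$ under
      which $X(\alpha)$ is uniform in $\F{Q}$ for every $\alpha \in \cA$.
    \item For an unsatisfiable instance, there is no solution in $\F{Q}[z]$.
  \end{itemize}
\end{theorem}
\begin{proof}
  For $1 \le i \le n+2s$, let $f_i \in \F{p}[z]$ be monic and irreducible of degree $s(n+i)+1$.
  For fixed $p$, an irreducible polynomial of any given degree can be found deterministically in
  time polynomial in the degree \cite{shoup}. The degrees are coprime to $s$, so the $f_i$ remain
  irreducible over $\F{Q}$ and have no roots there. Put $F=\prod_i f_i$, $F_i=F/f_i$ and
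  $\delta=\deg F-n-1$.

  For each $i$ we define a set $R_i$ of at most $\ell$ multiples of $F_i$, all of degree less than
  $\deg F$. The first $n$ sets encode the instance. For $i \le n$ and $v \in V_i$, let $\rho_{i,v}$
  be the polynomial part of $f_i \cdot \sum_{j=1}^{n} v(j) z^{-j}$, and let
  $R_i=\{\rho_{i,v}F_i \mid v \in V_i\}$. As Laurent series in $1/z$,
  \begin{equation}\label{eq:laurent}
    \frac{\rho_{i,v}F_i}{F}=\sum_{j=1}^{n} v(j) z^{-j}+O(z^{-n-1})\,.
  \end{equation}

  The last $2s$ sets supply the randomness. For $i>n$ let $R_i=\{b\rho_i F_i \mid b \in \F{p}\}$,
  where $\rho_i \in \F{p}[z]$ has degree less than $s$. Since $\deg f_i \ge n+s$, the elements of
  these sets have degree at most $\delta$. We choose the $\rho_i$ so that
  \begin{equation}\label{eq:span}
    \{\rho_i(\alpha)F_i(\alpha) \mid i>n\} \text{ spans } \F{Q} \text{ over } \F{p},
    \quad \text{for every } \alpha \in \cA\,.
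  \end{equation}
  To do so, consider the pairs $(\alpha,\lambda)$, where $\alpha \in \cA$ and
  $\lambda:\F{Q} \to \F{p}$ is a nonzero linear map. There are fewer than $Q^2$ pairs. Call a pair
  \emph{alive} if $\lambda(\rho_i(\alpha)F_i(\alpha))=0$ for all $\rho_i$ chosen so far. For a random
  $\rho$ of degree less than $s$, the value $\rho(\alpha)$ is uniform in $\F{Q}$, and
  $F_i(\alpha) \ne 0$. Hence some choice of the next $\rho_i$ keeps at most a $1/p$ fraction of the
  living pairs alive, and we find it by trying all $Q$ candidates. After $2s$ steps no pair is alive,
  which is (\ref{eq:span}).

  List $R_i$ as $r_{i,1},\ldots,r_{i,\ell}$, with repetitions if necessary. By the Chinese remainder
  theorem there is a polynomial $G$, as in the first item, with
  \[
  G(z,x) \equiv \prod_{j=1}^{\ell}(x-r_{i,j}) \pmod{f_i} \qquad \text{for all } i\,.
  \]
  Let $X \in \F{Q}[z]$ have degree less than $\deg F$. Each $\F{Q}[z]/(f_i)$ is a field, so $F$
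  divides $G(z,X)$ if and only if for each $i$ there is $r_i \in R_i$ with $X \equiv r_i \pmod{f_i}$.
  As $r_j \equiv 0 \pmod{f_i}$ for $j \ne i$, these congruences say that $X=\sum_i r_i$.
  Write $r_i=\rho_{i,v_i}F_i$ for $i \le n$. By (\ref{eq:laurent}), the sum has degree at most
  $\delta$ if and only if $\sum_{i \le n} v_i=0$, whatever the last $2s$ terms are.

  In particular, an unsatisfiable instance has no solution in $\F{Q}[z]$. For a satisfiable instance,
  fix $v_1,\ldots,v_n$ with sum zero and choose $r_i \in R_i$ uniformly and independently for $i>n$.
  Then $X=\sum_i r_i$ is always a solution, and $X(\alpha)$ is uniform by (\ref{eq:span}).
\end{proof}

\section{Covering Points by Curves}\label{sec:points}
We next turn the congruence into a target set. Fix an integer $L \ge 1$ and put
\[
\kappa=\lceil 20\log_p n \rceil, \qquad s=L\kappa+1, \qquad t=4s+\kappa, \qquad
Q=p^s, \qquad q=p^t\,.
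\]
Then $\gcd(s,t)=\gcd(s,\kappa)=1$, both $Q$ and $q$ are polynomial in $n$, and
\begin{equation}\label{eq:params}
  n^{20}Q^4 \le q \le Q^{4+1/L}, \qquad n^{20} \le Q^{1/L}\,.
\end{equation}
A \emph{vertical line} is a line on which $z$ is constant.

\begin{theorem}\label{thm:points}
  From a \VS{} instance of size $n$ one can compute, in deterministic polynomial time, a positive
  integer $\Delta<n^3$ and a target set $\cP$ so that the following hold.
  \begin{enumerate}
    \item $\Delta$ depends only on $n$, and $Q^2/2 \le |\cP| \le Q^2$. No point of $\cP$ has its
      coordinate $z$ in $\F{q}$.
    \item For a satisfiable instance, $\cP$ is covered by $nQ$ graphs $y=U(z)$, with
      $U \in \F{q}[z]$ of degree at most $\Delta$.
    \item For an unsatisfiable instance, every irreducible curve of degree at most $\Delta$, other
      than a vertical line, contains at most $2n^{12}$ points of $\cP$.
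  \end{enumerate}
\end{theorem}
\begin{proof}
  Take $F$, $G$ and $\delta$ from Theorem \ref{thm:cong} and put $\Delta=(\ell-1)\delta$.
  Since $s=O(\log n)$, we have $\Delta+\deg F+\ell \le n^3$ for large $n$. Define
  \[
  A(z,x)=z^{\Delta-\delta}x, \qquad B(z,x)=z^{\Delta}+\frac{G(z,x)}{F(z)}\,.
  \]
  Choose $\theta$ with $\F{p}(\theta)=\F{q}$. Because $\gcd(s,t)=1$, the element $\theta$ has degree
  $t \ge 3$ over $\F{Q}$. The target set is
  \[
  \cP=\bigl\{ \bigl(\alpha,\ A(\alpha,\xi)+\theta B(\alpha,\xi)\bigr) \bigm|
  \alpha \in \cA,\ \xi \in \F{Q} \bigr\}\,.
  \]
  Its coordinates lie in the field of degree $st=O(\log^2 n)$ over $\F{p}$, so it can be listed in
  polynomial time.

  The function $A+\theta B$ is defined over $\F{q}$, so $\cP$ is closed under the $q$-th power map.
  Also $\cA \cap \F{q}=\emptyset$. A point of $\cP$ determines $A(\alpha,\xi)$, because $1$ and
  $\theta$ are independent over $\F{Q}$, and hence it determines $\xi$. Thus $|\cP|=|\cA|Q$. At most
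  $2\sqrt Q$ elements of $\F{Q}$ lie in proper subfields, and the first item follows.

  For the second item, let $X \in \F{p}[z]$ be a solution. Then $G(z,X)$ has degree at most
  $\max\{\ell\delta,\ \deg F-1+(\ell-1)\delta\}=\deg F-1+\Delta$, and it is divisible by $F$. So
  $U=A(z,X)+\theta B(z,X)$ is a polynomial over $\F{q}$ of degree at most $\Delta$. Its graph contains
  the point indexed by $(\alpha,\xi)$ whenever $X(\alpha)=\xi$. Draw $nQ$ independent solutions from
  the distribution in Theorem \ref{thm:cong}. The expected number of uncovered points is at most
  $Q^2(1-1/Q)^{nQ} \le Q^2\exp(-n)<1$, so some choice covers $\cP$.

  For the third item, let $C(z,y)=0$ be the affine equation of an irreducible curve of degree
  $\gamma \le \Delta$ that is not a vertical line and contains more than $2n^{12}$ points of $\cP$.
  Let $S$ be the set of pairs $(\alpha,\xi)$ that index these points. We will produce a solution in
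  $\F{Q}[z]$.

  For $i=0,1,2$, let $C_i$ be obtained by raising the coefficients of $C$ to the power $Q^i$, and put
  \[
  \varphi_i=A+\theta^{Q^i}B\,.
  \]
  Each $C_i$ is irreducible, with the same total degree and the same positive degree in $y$ as $C$.
  The three elements $\theta^{Q^i}$ are distinct, so $A$ and $B$ are linear combinations over $\Fb$ of
  any two of the $\varphi_i$. We first lift the curve to the $(z,x)$-plane.

  \begin{claim}\label{cl:lift}
    There is an irreducible $H \in \Fb[z,x]$, of positive degree in $x$, that vanishes at more than
    $\delta$ points of $S$ and divides each of the polynomials
    $H_i=F^{\gamma}\, C_i(z,\varphi_i(z,x))$, $i=0,1,2$.
  \end{claim}
  \begin{proof}
    The polynomials $F$, $zF$ and $F\varphi_i$ have total degree at most $n^3$, so $H_i$ is a polynomial
    of degree at most $\gamma n^3 \le n^6$. It is nonzero, because $\varphi_i$ has degree $\ell$ in $x$ and
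    is therefore transcendental over $\Fb(z)$. For $(\alpha,\xi) \in S$ we have $H_0(\alpha,\xi)=0$. Raising
    this equation to the power $Q^i$ fixes $\alpha$ and $\xi$ and gives $H_i(\alpha,\xi)=0$.

    Write $H_i=H^* J_i$, where $H^*=\gcd(H_0,H_1,H_2)$. Each irreducible factor of $J_0$ divides
    $J_1+\lambda J_2$ for at most one $\lambda \in \Fb$, so some $J_1+\lambda J_2$ is coprime to $J_0$.
    By Fact \ref{fact:bezout}, the $J_i$ have at most $n^{12}$ common zeros. Hence $H^*$ vanishes at more
    than $n^{12}$ points of $S$. One of its at most $n^6$ irreducible factors, say $H$, vanishes at more
    than $n^6>\delta$ of them.

    If $H$ did not involve $x$, it would be a scalar multiple of $z-\alpha$ with $\alpha \in \cA$. Then
    $C(\alpha,\varphi_0(\alpha,x))$ would vanish identically. Since $\varphi_0(\alpha,x)$ is nonconstant,
    $z-\alpha$ would divide $C$, and our curve would be a vertical line.
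  \end{proof}

  Let $E$ be the field of fractions of $\Fb[z,x]/(H)$. It is a finite extension of $\Fb(z)$. From now on
  we regard $x$, $A$, $B$ and the $\varphi_i$ as elements of $E$, where $C_i(z,\varphi_i)=0$.
  Let $j$ be the degree of $C$ in $y$. Then $[\Fb(z,\varphi_i):\Fb(z)]=j$ for each $i$, so
  $\mu=[E:\Fb(z,\varphi_i)]$ does not depend on $i$, and $[E:\Fb(z)]=\mu j$.
  If $\varphi_i$ is nonconstant, then $[\Fb(z,\varphi_i):\Fb(\varphi_i)] \le \gamma$. By Fact
  \ref{fact:poles},
  \begin{equation}\label{eq:fewpoles}
    \text{each } \varphi_i \text{ has at most } \mu\Delta \text{ poles.}
  \end{equation}
  The term $z^{\Delta}$ in $B$ provides a bound in the opposite direction.

  \begin{claim}\label{cl:poles}
    Let $v$ be a place of $E$ with $\pole_v(z)=k>0$. Then $\pole_v(\varphi_i) \ge \Delta k$ for at least
    two values of $i$.
  \end{claim}
  \begin{proof}
    If $\pole_v(x) \ge \delta k$, then $\pole_v(A) \ge \Delta k$. Otherwise every term of $G(z,x)$ has pole
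    order at most $(\deg F-1+\Delta)k$. In that case $\pole_v(G/F)<\Delta k$, and so $\pole_v(B)=\Delta k$.
    If two of the $\varphi_i$ had pole order less than $\Delta k$, then so would both $A$ and $B$, which we
    have just excluded.
  \end{proof}

  By Fact \ref{fact:poles}, $z$ has $\mu j$ poles. Summing Claim \ref{cl:poles} over these places and
  comparing with (\ref{eq:fewpoles}) gives
  \[
  2\Delta\mu j \le 3\mu\Delta\,.
  \]
  Hence $j=1$, and every $\varphi_i$ lies in $\Fb(z)$. So do $A$ and $x=A/z^{\Delta-\delta}$. It follows
  that $E=\Fb(z)$ and $\mu=1$.

  Now two of the $\varphi_i$ have a pole of order at least $\Delta$ at infinity, and at most $\Delta$ poles
  in all. They are therefore polynomials in $z$ of degree $\Delta$, and $A$ and $B$ are polynomials of
  degree at most $\Delta$. The rational function $x$ satisfies the monic equation
  \[
  G(z,x)=F\cdot(B-z^{\Delta})
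  \]
  over $\Fb[z]$, so it is a polynomial $X(z)$. The same equation shows that $F$ divides $G(z,X)$, and
  $\deg A \le \Delta$ gives $\deg X \le \delta$. Thus $X$ is a solution.

  Finally, $H$ is irreducible and $H(z,X(z))=0$, so $H$ is a scalar multiple of $x-X(z)$. By Claim
  \ref{cl:lift}, $X$ takes values in $\F{Q}$ at more than $\delta$ distinct points of $\F{Q}$. By
  interpolation, $X \in \F{Q}[z]$. Theorem \ref{thm:cong} now shows that the instance is satisfiable.
\end{proof}

\section{Reed--Muller Decoding Hardness}\label{sec:main}
We combine Theorem \ref{thm:points} with the two directions of the correspondence between
superposition and covering.

\begin{theorem}\label{thm:main}
  Fix $\varepsilon>0$. From a \VS{} instance of size $n$ one can compute, in deterministic polynomial
  time, a power $q$ of $p$, integers $D<q$ and $W$, and a target set $\cP$ so that the following hold.
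  \begin{itemize}
    \item $q$, $D$ and $W$ depend only on $n$ and are polynomially bounded.
    \item For a satisfiable instance, $\rk_D(\cP) \le \wt_D(\cP) \le W$.
    \item For an unsatisfiable instance, $\wt_D(\cP) \ge \rk_D(\cP)>q^{1/4-\varepsilon}\,W$.
  \end{itemize}
\end{theorem}

Theorems \ref{thm:rm} and \ref{thm:sym} follow at once by Lemma \ref{lem:syndrome}. For Corollary
\ref{cor:pre}, take $p=m=2$ and replace each symbol $a \in \F{q}$, in the codewords and in the
given word, by the binary string $(\Tr(ab))_{b \in \F{q}}$, where $\Tr$ is the trace to $\F{2}$.
This gives a binary linear code of length $N=q^4$ and multiplies every distance by exactly $q/2$.
The code depends only on $n$, so the result of any preprocessing can serve as advice for deciding \VS.

To prove Theorem \ref{thm:main}, apply Theorem \ref{thm:points} with $L=\lceil 1/\varepsilon \rceil$
and put
\[
D=\left\lfloor \frac{q-1}{\Delta} \right\rfloor, \qquad W=nQq\,.
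\]
Note that $D \ge q/\Delta-2 \ge q/(2n^3)$.

\subsection{Completeness}
If the instance is satisfiable, then $\cP$ is covered by $nQ$ graphs of polynomials over $\F{q}$ of
degree at most $\Delta$. Since $D\Delta<q$, Lemma \ref{lem:covtosup} gives $\wt_D(\cP) \le nQq=W$.

\subsection{Soundness}
\begin{lemma}
  If the instance is unsatisfiable, then $\rk_D(\cP)>qQ^2/n^{17}$.
\end{lemma}
\begin{proof}
  Suppose that $\rk_D(\cP) \le w:=qQ^2/n^{17}$. We have $|\cP| \le Q^2 \le w$. By (\ref{eq:params}),
  $Q^2\sqrt q \le q/n^{10}$, so the parameter $e$ of Theorem \ref{thm:suptocov} satisfies
  \[
  e \le \lceil 2\sqrt w\, \rceil \le Q\sqrt q \le q/n^{10} \le D/6\,.
  \]
  That theorem covers $\cP$ by irreducible curves whose degrees sum to at most
  $4w/D \le 8Q^2/n^{14}$. Since $|\cP| \ge Q^2/2$, one of these curves, say $\Gamma$, contains at least
  $n^{14}/16>2n^{12}$ points of $\cP$. Let $\gamma \le Q^2$ be its degree and $\nu$ its number of
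  rational points. By Theorem \ref{thm:suptocov} and Fact \ref{fact:weil},
  \begin{equation}\label{eq:sandwich}
    \gamma(D-3e)-Q^2 \le \nu \le q+1+\gamma^2\sqrt q\,.
  \end{equation}

  A vertical line through a point of $\cP$ has equation $z=\alpha$ with $\alpha \notin \F{q}$, so its only
  rational point is its point at infinity. The left inequality in (\ref{eq:sandwich}) gives
  $\nu \ge D/2-Q^2>1$. Hence $\Gamma$ is not a vertical line.

  By Theorem \ref{thm:points}, we must then have $\gamma \ge \Delta+1$. Dividing (\ref{eq:sandwich}) by
  $\gamma$ and using $D \ge q/\Delta-2$, we get
  \[
  \frac{q}{\Delta}-\frac{q}{\Delta+1} \le 3e+Q^2\sqrt q+Q^2+3 \le \frac{5q}{n^{10}}\,.
  \]
  The left side equals $q/(\Delta(\Delta+1))$, which is at least $q/n^6$. This is a contradiction.
\end{proof}

The ratio of this lower bound to $W$ is $Q/n^{18}$. By (\ref{eq:params}),
\[
\frac{Q}{n^{18}} \ge Q^{1-1/L} \ge q^{(1-1/L)/(4+1/L)} \ge q^{1/4-1/L} \ge q^{1/4-\varepsilon}\,,
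\]
and Theorem \ref{thm:main} is proved.

\end{document}
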